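\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\usepackage[a4paper,scale={0.74,0.76}]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bP}{\mathrm{P}}
\newcommand{\bE}{\mathrm{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\gep}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}

\begin{document}

\title{Quenched scaling for a charged polymer with Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study simple random walk on $\Z^3$ whose $n$ monomers carry frozen i.i.d.\ charges and interact through the Coulomb potential. We determine the \emph{quenched free energy} up to powers of $\log n$, at every temperature and uniformly in the charge bias $\delta\in[0,1]$: it is of order $n^{3/5}+n\delta^{10/11}$. There is therefore a phase transition when the net charge is of order $n^{14/25}$.

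Below this threshold the polymer \emph{collapses}: almost all monomers lie in polylogarithmically many balls of radius $n^{1/5}$. This covers centred charges, for which the diameter is nevertheless at least $n^{2/5}$. Above the threshold the polymer forms a \emph{necklace} of $n\delta^{25/11}$ pearls of radius $\delta^{-5/11}$, which remain distinct up to scale $\delta^{-13/11}$.

The main tool is a lower bound on small-ball probabilities for sums of independent vectors, obtained from the Hobby--Rice theorem. It shows that screening costs only a polylogarithmic amount per occupied site. The exponents arise because the chain moves its excess charge out of the pearls along cables made of many parallel strands.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

A polyampholyte is a polymer with charges of both signs, placed along the chain in an order that is fixed at synthesis. Proteins are the standard example. Kantor and Kardar~\cite{KK91} modelled such a chain by a walk with random charges. For the physical case, the Coulomb interaction in three dimensions, there are two basic questions:
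\begin{itemize}
\item[(1)] Does a chain with a small net charge collapse?
\item[(2)] How large a net charge is needed to break it up, and what shape does it then take?
\end{itemize}
Higgs and Joanny~\cite{HJ91} predicted collapse on the basis of Debye--H\"uckel theory. Kantor, Li and Kardar~\cite{KLK92} found that the net charge is decisive. Kantor and Kardar~\cite{KK94,KK95} compared the chain to a charged drop, which splits into a necklace of pearls beyond the Rayleigh limit. They also pointed out that the necklace is hard to quantify for a random sequence, because the charge fluctuations of its parts are comparable to their mean charges. These works rest on heuristics and simulation; see \cite{DCR04} for a review.

The mathematical literature on random charges has dealt with the \emph{on-site} interaction. Caravenna, den Hollander, P\'etr\'elis and Poisat~\cite{CdHPP16} solved the annealed model on $\Z$, and listed both quenched charges and the Coulomb potential among their open problems (Section~1.5, items 10 and 12). Berger, den Hollander and Poisat~\cite{BdHP18} treated the annealed model on $\Z^d$, and Poisat~\cite{P25} a directed quenched model on $\Z$. For Coulomb repulsion between \emph{equal} charges, Mueller and Li~\cite{ML26} determined the size of a Brownian polymer up to logarithms. We know of no earlier rigorous answer to (1) or (2).

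In this paper we answer both questions, up to logarithmic factors, for the quenched model of \cite{CdHPP16} on $\Z^3$ with the Coulomb potential in place of the on-site one.

Section~\ref{ss:model} defines the model. The theorems are stated in Sections~\ref{ss:fe}--\ref{ss:path} and discussed in Section~\ref{ss:disc}. Section~\ref{s:prelim} collects preliminaries, Section~\ref{s:lower} bounds the partition function from below, and Section~\ref{s:upper} completes the proofs. Appendices~\ref{AppA}--\ref{AppB} contain routine estimates.

\subsection{Model and assumptions}\label{ss:model}

Let $S=(S_i)_{i\ge0}$ be simple random walk on $\Z^3$ with $S_0=0$, with law $\bP$ and expectation $\bE$. Put $p_t(x)=\bP(S_t=x)$. The lattice Coulomb potential is the Green function
\[
G(x)=\sum_{t\ge0}p_t(x),\qquad \frac{c}{1+|x|}\le G(x)\le\frac{C}{1+|x|}.
\]
Let $\omega=(\omega_i)_{i\ge1}$ be i.i.d.\ under $\bbP$, with mean $0$, variance $1$ and $\bbE[e^{t\omega_1}]<\infty$ for all $t\in\R$. For a \emph{charge bias} $\delta\in[0,1]$, let $\bbP^\delta$ be the i.i.d.\ law with marginal proportional to $e^{\delta\omega_1}\bbP(\mathrm{d}\omega_1)$. The mean charge $m=\bbE^\delta[\omega_1]$ satisfies $c\delta\le m\le C\delta$. Write $\Omega_t=\sum_{i=1}^t\omega_i$, so that $\Omega_n$ is the net charge. The bias may depend on $n$.

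For $\beta\in(0,\infty)$, the Hamiltonian, the quenched partition function and the \emph{quenched polymer measure} are
\begin{equation}
H_n^\omega(S)=\sum_{i,j=1}^n\omega_i\omega_j\,G(S_i-S_j),\qquad
Z_n^{\omega,\beta}=\bE\big[e^{-\beta H_n^\omega}\big],\qquad
\frac{\mathrm{d}\bP_n^{\omega,\beta}}{\mathrm{d}\bP}=\frac{e^{-\beta H_n^\omega}}{Z_n^{\omega,\beta}}.
\end{equation}
The terms with $i=j$ do not affect $\bP_n^{\omega,\beta}$. They make $H_n^\omega$ non-negative.

To describe the shape of the polymer we use its range $\cR=\{S_0,\dots,S_n\}$ and its \emph{covering numbers}. Let $B(x,u)$ be the set of sites within Euclidean distance $u$ of $x\in\Z^3$, and define
\begin{equation}
N(u,\theta)=\min\Big\{J\colon \exists\,x_1,\dots,x_J\text{ with }
\#\big\{1\le i\le n\colon S_i\in\textstyle\bigcup_jB(x_j,u)\big\}\ge\theta n\Big\}.
\end{equation}
Fix an arbitrary $\alpha\ge1$ and put
\[
\gep=(\log n)^{-\alpha},\qquad \Lambda=\lceil(\log n)^2\rceil.
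\]
Throughout, $n$ is large, and constants $c,C\in(0,\infty)$ depend only on $\beta$, $\bbP$ and $\alpha$. We write $A\lesssim B$ if $A\le\Lambda^CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. A statement holds for \emph{typical charges} if it fails with a $\bbP^\delta$-probability that decays faster than any power of $n$, uniformly in $\delta\in[0,1]$. It holds \emph{with overwhelming probability} if, for typical charges, its $\bP_n^{\omega,\beta}$-probability is at least $1-\exp(-n^{3/5})$.

\subsection{Theorems: free energy}\label{ss:fe}

\begin{theorem}\label{thm:fe}
For every $\beta\in(0,\infty)$ and typical charges,
\begin{equation}
-\log Z_n^{\omega,\beta}\approx n^{3/5}+n\,\delta^{10/11}.
\end{equation}
\end{theorem}

The two terms are equal at $\delta=n^{-11/25}$, where the net charge is of order $n^{14/25}$. We call $\delta\le n^{-11/25}$ the \emph{collapsed phase} and $\delta\ge n^{-11/25}$ the \emph{necklace phase}.

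\subsection{Theorems: path properties}\label{ss:path}

The next two theorems justify these names.

\begin{theorem}\label{thm:coll}
Let $\delta\le n^{-11/25}$. With overwhelming probability, for all $u\ge1$ and $\theta\in[\gep,1-\gep]$,
\begin{equation}
N(u,\theta)\approx\max\big\{1,\,n^{3/5}u^{-3}\big\}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:neck}
Let $\delta\ge n^{-11/25}$. With overwhelming probability, for all $\theta\in[\gep,1-\gep]$,
\begin{equation}
\begin{aligned}
N(u,\theta)&\approx n\delta^{10/11}u^{-3}, &&1\le u\le\delta^{-5/11},\\
N(u,\theta)&\approx n\delta^{25/11}, &&\delta^{-5/11}\le u\le\delta^{-13/11},\\
N(u,\theta)&\gtrsim n\delta^{12/11}u^{-1}, &&u\ge\delta^{-13/11}.
\end{aligned}
\end{equation}
\end{theorem}

The first two lines say that almost all monomers lie in $n\delta^{25/11}$ three-dimensional pearls of radius $\delta^{-5/11}$. The plateau in the second line says that the pearls are far apart: balls of the much larger radius $\delta^{-13/11}$ do not cover the chain more efficiently.

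\begin{theorem}\label{thm:diam}
With overwhelming probability,
\begin{equation}
|\cR|\approx n^{3/5}+n\delta^{10/11},\qquad
\frac{\Omega_n^2}{n^{3/5}+n\delta^{10/11}}\lesssim\diam\cR\lesssim n^{3/5}+n\delta^{10/11}.
\end{equation}
\end{theorem}

For $\delta=0$ we have $\Omega_n^2\ge n/\log n$ with probability tending to one. The chain is then collapsed on scale $n^{1/5}$, and yet $n^{2/5}\lesssim\diam\cR\lesssim n^{3/5}$.

\subsection{Discussion}\label{ss:disc}

\step{1} Take $\delta=n^{\xi-1}$ with $\xi\le1$. Then $-\log Z_n^{\omega,\beta}=n^{\max\{3/5,\,(1+10\xi)/11\}+o(1)}$. Consider the smallest ball that contains $\gep n$ monomers, with $\alpha$ large. Its radius is $n^{1/5+o(1)}$ for $\xi<14/25$, and at least $n^{(12\xi-1)/11+o(1)}$ for $\xi>14/25$. The exponent thus \emph{jumps} from $1/5$ to at least $13/25$.

The theorems also hold for a uniformly chosen $\pm1$ sequence with prescribed net charge $Q\in[0,n/2]$, with $\delta$ replaced by $Q/n$. Indeed, for $\tanh\delta=Q/n$ this law is $\bbP^\delta$ conditioned on an event of probability at least $1/(n+1)$. Derrida and Higgs~\cite{DH94} used such a conditioning for the directed model.

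\step{2} Here is the heuristic behind the exponents, with logarithms ignored. Confinement to scale $r$ costs $r^{-2}$ per monomer, and screening costs one unit per occupied site. So a pearl of radius $r$ has $r^5$ monomers and costs $r^3$. Its excess charge is $Q=\delta r^5$.

The chain can export this charge by leaving the pearl along stretches that happen to be positive. With $k$ stretches of total length $r^5$ it can export $(kr^5)^{1/2}$, so it needs $k=\delta^2r^5$ strands. These are cheapest when bundled into a cable of radius $\rho=k^{1/3}$, at cost $\rho^2$ per unit length. A cable of length $s$ has Coulomb energy $Q^2/s$. The balance $\rho^2s=Q^2/s=r^3$ gives
\[
\rho=\delta^{-1/11},\qquad r=\rho^5,\qquad s=\rho^{13}.
\]
To keep the cable thin, the long neutral parts of the strands must be stored in a hierarchy of smaller pearls, each shared by all the strands.

\step{3} The predictions in \cite{KK94,KK95} concern chains with excluded volume. Our model, like that of \cite{CdHPP16}, has none, so the numerical exponents should not be compared. The theorems confirm the qualitative picture of collapse followed by a necklace. However, the usual arguments give the wrong threshold for this model. Rayleigh's criterion $Q^2/n^{1/5}=n^{3/5}$ gives $Q=n^{2/5}$. A necklace of neutral segments joined by a single strand, as in Wolfling and Kantor~\cite{WK98}, has heuristic cost $n\delta^{4/5}$ and gives $Q=n^{1/2}$. The cables beat both.

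\step{4} The scale $n^{1/5}$ comes from the competition between confinement and range studied by Donsker and Varadhan~\cite{DV79}. It appears for the annealed on-site model in \cite[Chapter~8]{dH09}. The coarse-graining in Section~\ref{ss:regular} is a simple version of arguments for random obstacles~\cite{S98}. The idea of storing neutral segments in pearls comes from \cite{KK94,WK98}.

Lemma~\ref{lem:bal} is a reverse Littlewood--Offord inequality in the tradition of Beck~\cite{B83}, with explicit dependence on the dimension. Its proof combines the theorems of Hobby and Rice~\cite{HR65} and of Bansal, Dadush, Garg and Lovett~\cite{BDGL}. B\'ar\'any and Lov\'asz~\cite{BL82} use Borsuk's theorem for a related counting problem.

\step{5} We do not determine the powers of $\log n$, so the results are informative mainly when $\delta$ decays like a power of $n$. We do not prove that the globule in the collapsed phase is unique, and our bounds on the diameter do not match. For $\delta=0$, minimising the cost $sk^{2/3}+Q^2/s+(Q^2/k)^{3/5}$ of one cable with $Q=\sqrt n$ suggests that the net charge sits at distance $n^{13/28}$ from the globule. This is only a conjecture: the cost $n^{15/28}$ lies below the resolution of Theorem~\ref{thm:fe}.

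\section{Preliminaries}\label{s:prelim}

Let $\rho$ be the power of two with $\rho\le\min\{n^{1/25},\delta^{-1/11}\}<2\rho$, and put
\begin{equation}
\Phi=n\rho^{-10}.
\end{equation}
Then $\Phi\ge n^{3/5}$, and $\Phi$ equals $n^{3/5}+n\delta^{10/11}$ up to a bounded factor. Always $\delta\le\rho^{-11}$ and $\rho^{25}\le n$. In the collapsed phase $n\rho^{-25}\le C$, and in the necklace phase $\delta\ge c\rho^{-11}$.

\subsection{The Coulomb norm}

For finitely supported $f,g\colon\Z^3\to\R$ put
\[
\|g\|_G^2=\sum_{x,y}g(x)G(x-y)g(y),\qquad \cE(f)=\tfrac16\sum_{\text{edges }\{x,y\}}(f(x)-f(y))^2 .
\]
Then $H_n^\omega=\|q\|_G^2$, where $q(x)=\sum_{i=1}^n\omega_i\mathbf 1_{\{S_i=x\}}$ is the charge field. Since $G$ inverts the operator with quadratic form $\cE$, and $\cE(f)\le2\|f\|_2^2$, we have
\begin{equation}\label{dual}
\|g\|_G=\sup\{\langle g,f\rangle\colon\cE(f)\le1\},\qquad \|g\|_G^2\ge\tfrac12\|g\|_2^2 .
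\end{equation}
For a probability measure $\pi$ on $\Z^3$,
\begin{equation}\label{atom}
\|\pi\|_2^2\le\|\pi\|_\infty,\qquad \|\pi\|_G^2\le\sup_y\sum_x\pi(x)G(x-y)\le C\|\pi\|_\infty^{1/3}.
\end{equation}
Charges placed along a line are almost orthogonal. Let $e_1=(1,0,0)$.

\begin{lemma}\label{lem:orth}
Let $w\ge1$ be an integer and $1\le L\lesssim1$. If $g_j$ is supported in $B(jwe_1,Lw)$ for $0\le j\le n$, then $\|\sum_jg_j\|_G^2\lesssim\sum_j\|g_j\|_G^2$.
\end{lemma}

\begin{proof}
Let $\chi_j$ be a $(Lw)^{-1}$-Lipschitz function with values in $[0,1]$ that is $1$ on $B(jwe_1,Lw)$ and $0$ outside $B(jwe_1,2Lw)$. By \eqref{dual},
\[
\Big\langle\sum_jg_j,f\Big\rangle=\sum_j\langle g_j,\chi_jf\rangle\le\Big(\sum_j\|g_j\|_G^2\Big)^{1/2}\Big(\sum_j\cE(\chi_jf)\Big)^{1/2}.
\]
With $V=\bigcup_jB(jwe_1,4Lw)$ we have $\sum_j\cE(\chi_jf)\lesssim\cE(f)+w^{-2}\|f\mathbf 1_V\|_2^2$. The row sums of $G$ restricted to $V$ are $\lesssim w^2$. Hence
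\[
\|f\mathbf 1_V\|_2^2\le\|f\mathbf 1_V\|_G\,\cE(f)^{1/2}\lesssim w\|f\mathbf 1_V\|_2\,\cE(f)^{1/2},
\]
and so $\sum_j\cE(\chi_jf)\lesssim\cE(f)$.
\end{proof}

\subsection{Typical charges}

The two lemmas below are proved in Appendix~\ref{AppA}.

\begin{lemma}\label{lem:conc}
Let $(v_i)_{i\in I}$ be non-random vectors in a Hilbert space. Let $\xi_i$ be either $\omega_i-m$ or independent uniform signs. Then
\[
\Big\|\sum_{i\in I}\xi_iv_i\Big\|\le\Lambda\Big(\sum_{i\in I}\|v_i\|^2\Big)^{1/2}
\]
outside an event of probability at most $\exp(-(\log n)^{5/4})$.
\end{lemma}

If $|I|\le\rho^{22}$, then $m|I|^{1/2}\le C$. By Cauchy--Schwarz, typical charges therefore satisfy
\begin{equation}\label{conc}
\Big\|\sum_{i\in I}\omega_iv_i\Big\|\le2\Lambda\Big(\sum_{i\in I}\|v_i\|^2\Big)^{1/2}
\end{equation}
simultaneously for any $n^C$ such families fixed in advance. Taking $v_i=1$, we see that typical charges satisfy, for all $0\le s<t\le n$,
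\begin{equation}\label{holder}
\begin{aligned}
|\Omega_t-\Omega_s-m(t-s)|&\le\Lambda\sqrt{t-s},\\
|\Omega_t-\Omega_s|&\le2\Lambda\sqrt{t-s}\quad\text{ if }t-s\le\rho^{22}.
\end{aligned}
\end{equation}

Now let $n$ be even, and consider $\Omega$ at \emph{even times only}. Define
\begin{equation}
M_t=\min\Big\{\max_{0\le s\le t}\Omega_s,\ \max_{t\le s\le n}\Omega_s\Big\},\qquad D_t=M_t-\Omega_t\ge0 .
\end{equation}
The function $M$ increases and then decreases, and its oscillation on any interval is at most that of $\Omega$. Also $M_0=D_0=D_n=0$. An \emph{excursion} is an interval $(a,b)$ between consecutive zeros of $D$ with $b-a>2$. On it $M$ equals the constant $\min\{\Omega_a,\Omega_b\}$, which we call its \emph{level}. Its \emph{depth} is the maximum of $D$ on $(a,b)$.

\begin{lemma}\label{lem:typ}
Suppose that $\rho\ge\Lambda^2$. Typical charges satisfy:\\
{\rm (i)} For every integer $h\ge1$, the oscillation of $\Omega$ exceeds $h$ on every subinterval of $[0,n]$ of length at least $\Lambda h^2$.\\
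{\rm (ii)} For every integer $h\in[\rho^3,\rho^{11}]$, every real interval of length $h$ contains the levels of at most $\Lambda$ excursions of depth at least $h$.
\end{lemma}

\section{Lower bound on the partition function}\label{s:lower}

The goal of this section is the following bound.

\begin{proposition}\label{prop:lower}
For typical charges, $-\log Z_n^{\omega,\beta}\lesssim\Phi$.
\end{proposition}

If $\rho<\Lambda^2$, then $\Phi\approx n$ and it suffices to keep one straight path, whose energy is $\lesssim n$ by \eqref{holder}. So assume $\rho\ge\Lambda^2$. We may take $n$ even, because one more monomer changes $\|q\|_G$ by at most $C\Lambda$.

We will construct a path law $\mu$, depending on $\omega$, whose \emph{mean} charge field has energy $\lesssim\Phi$. Section~\ref{ss:bal} provides the tool for keeping $q$ close to its mean. Section~\ref{ss:pieces} defines the building blocks of $\mu$, Section~\ref{ss:sched} arranges them, and Section~\ref{ss:concl} concludes.

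\subsection{A balancing lemma}\label{ss:bal}

We use two published results.
\begin{itemize}
\item[(HR)] (Hobby and Rice~\cite{HR65}.) For any $k$ integrable functions on an interval, there is a $\{\pm1\}$-valued function with at most $k$ sign changes that is orthogonal to all of them.
\item[(GS)] (Bansal, Dadush, Garg and Lovett~\cite{BDGL}.) Given finitely many $v_j\in\R^k$ with $\|v_j\|_2\le1$, and $x_j\in[-1,1]$, there are random signs $\tau_j$ such that $Y=\sum_j(\tau_j-x_j)v_j$ satisfies $E[e^{\langle\theta,Y\rangle}]\le e^{20\|\theta\|_2^2}$ for all $\theta\in\R^k$. In particular, $E[\langle\theta,Y\rangle^2]\le40\|\theta\|_2^2$.
\end{itemize}

\begin{lemma}\label{lem:bal}
Let $U\subset\Z^3$ have $k\ge1$ elements. Let $X_1,\dots,X_n$ be independent centred random vectors in $\R^U$ with $\|X_j\|_2\le b$. Then
\begin{equation}
P\Big(\Big\|\sum_jX_j\Big\|_G\le Cb\sqrt k\,\log n\Big)\ge\exp\big(-Ck(\log n)^2\big).
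\end{equation}
\end{lemma}

\begin{proof}
The proof has 2 Steps.

\step{1} First let $X_j=\sigma_jv_j$, with independent uniform signs $\sigma_j$. Call $\sigma$ \emph{good} if $\|\sum_j\sigma_jv_j\|_G^2\le40G(0)b^2k$.

Fix any $\sigma$. Apply (HR) to the $k$ coordinates of the function on $(0,n]$ that equals $\sigma_jv_j$ on $(j-1,j]$. Let $\phi$ be the resulting sign function, and $x_j=\int_{j-1}^j\phi$. Then $\sum_jx_j\sigma_jv_j=0$. Put $\tau_j=x_j$ if $|x_j|=1$, and choose the other $\tau_j$ by (GS), applied to the vectors $\sigma_jv_j/b$. The vector $\sum_j\tau_j\sigma_jv_j$ then has second-moment matrix at most $40b^2$ times the identity. The trace of $G$ on $U$ is $G(0)k$, so $\tau\sigma$ is good for some outcome $\tau$.

Each $\tau_j$ is a value that $\phi$ takes on $(j-1,j)$. Hence $\tau$ has at most $k$ sign changes, and there are at most $2n^k$ such sequences. For each of them $\sigma\mapsto\tau\sigma$ is a bijection. It follows that $P(\sigma\text{ is good})\ge1/(2n^k)$.

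\step{2} In general let $K=\lceil\log_2n\rceil$. Take independent copies $X_j^{w}$, $w\in\{\pm1\}^K$, of each $X_j$, and independent uniform labels $w_j\in\{\pm1\}^K$. Then $(X_j^{w_j})_j$ has the law of $(X_j)_j$. Given the copies, $\sum_jX_j^{w_j}$ has mean $A=2^{-K}\sum_{j,w}X_j^w$, and
\[
E\|A\|_G^2=2^{-K}\sum_jE\|X_j\|_G^2\le G(0)kb^2 .
\]
So $\|A\|_G\le Cb\sqrt k$ with probability at least $1/2$.

Now reveal the first bits of all labels, then the second bits, and so on. In each of these $K$ rounds the conditional mean changes by $\sum_j\sigma_jv_j$. Here the $\sigma_j$ are the new bits, and the $v_j$ are known and satisfy $\|v_j\|_2\le b$. Apply Step~1 in each round.
\end{proof}

\subsection{Links, strands and coils}\label{ss:pieces}

A \emph{segment} $\sigma=(a,b,x,y)$ prescribes $S_a=x$ and $S_b=y$, where $0\le a<b\le n$. Its length is $t=b-a$. We put a law on the paths in three kinds of segments. In each case $\pi_i$ denotes the law of $S_i$, and
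\[
d_i=\min\{i-a,b-i\},\qquad \bar q_\sigma=\sum_{a<i\le b}\omega_i\pi_i .
\]
Up to translation there are at most $n^C$ segments. So \eqref{conc} holds for typical charges for all the families of vectors used below, in both $\|\cdot\|_2$ and $\|\cdot\|_G$.

\subsubsection*{Links}
A segment is a \emph{link} if $t\le\rho^{22}$, $p_t(y-x)>0$ and $|y-x|\le\Lambda^2\sqrt t$. If $t\ge2$, then draw the position at time $a+\lfloor t/2\rfloor$ from the random walk bridge, conditioned on both halves being links. Continue independently in the two halves. The next lemma is proved in Appendix~\ref{AppB}.

\begin{lemma}\label{lem:link}
The path in a link stays in $B(x,C\Lambda^2\sqrt t)$. Its law has density at most $\exp(tn^{-2})$ with respect to the bridge. Moreover,
\begin{equation}\label{link}
-\log p_t(y-x)\lesssim1,\qquad \|\pi_i\|_\infty\lesssim(1+d_i)^{-3/2}.
\end{equation}
\end{lemma}

By \eqref{atom} and \eqref{conc}, for typical charges,
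\begin{equation}\label{linkq}
\|\bar q_\sigma\|_2\lesssim1\quad\text{ for every link }\sigma .
\end{equation}

\subsubsection*{Strands}
A segment is a \emph{strand} if $a,b$ are even, $\rho^6\le t\le2\rho^6$, $x,y\in2\Z e_1$ and $|y-x|\le5\Lambda\rho^5$. We bisect it repeatedly, by the following rule. A segment of length $t\ge4\rho^2$ is cut at an even time nearest to its middle. The position at that time is the linear interpolation of the endpoints, rounded to $2\Z e_1$, plus $We_1$. Here $W$ is uniform on the even integers in $[0,t/\rho]$, independently for each bisection. Call all segments that can arise in this way \emph{substrands}, including the strand itself.

A bisection raises the speed $|y-x|/t$ by at most $4/\rho$, and there are $O(\log n)$ generations. So all speeds are at most $6\Lambda/\rho$. The final segments have lengths in $[\rho^2,4\rho^2)$ and are therefore links. We fill them in independently. The path stays within distance $\lesssim\rho$ of the axis and $\lesssim\rho^5$ of its starting point.

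The random shifts $W$ smear the charge along the axis, as the next lemma shows.

\begin{lemma}\label{lem:strand}
For typical charges, every substrand has $\|\bar q_\sigma\|_2\lesssim1$ and $\|\bar q_\sigma\|_G\lesssim\rho^{1/2}$.
\end{lemma}

\begin{proof}
The bisection times are non-random. Let $Y_i$ be the starting point of the link that contains time $i$, and let $d_i'\le2\rho^2$ be the distance from $i$ to the nearest endpoint of that link. We claim that
\begin{equation}\label{spread}
P\big(Y_i\in B(z,h)\big)\lesssim\frac{h\rho}{d_i+\rho^2}\qquad\forall\,z\in\Z^3,\ h\ge\rho .
\end{equation}
This is trivial if $d_i\le4\rho^2$. Otherwise, consider the polygonal line through the endpoints of the links. At time $i$ it is within distance $\lesssim\rho$ of $Y_i$. Up to rounding errors of total size $O(\log n)$, it is an affine function of the independent shifts. The shift of the first bisection has coefficient at least $d_i/t$, and is uniform on at least $t/(2\rho)$ even integers. Conditioning on the other shifts gives \eqref{spread}.

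Given the endpoints of the links, $S_i$ lies within distance $\lesssim\rho$ of $Y_i$ and has atoms of size $\lesssim(1+d_i')^{-3/2}$. Therefore
\[
\|\pi_i\|_\infty\lesssim\frac{\rho^2}{d_i+\rho^2}(1+d_i')^{-3/2},\qquad
\sup_zE\,G(S_i-z)\lesssim\frac{\rho^2}{d_i+\rho^2}(1+d_i')^{-1/2}.
\]
For the second bound, use \eqref{atom} when $|Y_i-z|\le\Lambda^C\rho$. By \eqref{spread}, each of the $O(\log n)$ further dyadic shells contributes $\lesssim\rho/(d_i+\rho^2)$, and distances beyond $n$ contribute at most $C/n$.

In the $j$-th link from the nearer end, $d_i+\rho^2\ge cj\rho^2$. Summing, we get $\sum_i\|\pi_i\|_2^2\lesssim1$ and $\sum_i\|\pi_i\|_G^2\lesssim\rho$. Now apply \eqref{conc}.
\end{proof}

\subsubsection*{Coils}
A \emph{type} is a power of two $r\in[\rho,\rho^5]$. A \emph{coil of type $r$} is a segment with $a,b$ even and $x=y$, with the following law. If $t\le4\Lambda r^2$, then it is a single link. Otherwise, divide the even times in $(a,b)$ into consecutive \emph{windows} having between $\Lambda r^2$ and $2\Lambda r^2$ elements. Mark each of these times independently with probability $r^{-2}$, conditioned on every window containing between $1$ and $4\Lambda$ marks. In each window the condition fails with probability at most $e^{-c\Lambda}$. Mark $a$ and $b$ as well. Between consecutive marks, which are at most $8\Lambda r^2$ apart, run independent links from $x$ to $x$. The path stays within distance $\lesssim r$ of $x$.

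The random marks make the path stationary away from the two ends, up to parity.

\begin{lemma}\label{lem:coil}
For typical charges, every coil of type $r$ with $|\Omega_b-\Omega_a|\le3\Lambda$ satisfies
\begin{equation}\label{coil}
\bar q_\sigma=g_\sigma+\sum_{a<2j\le b}(\omega_{2j}-\omega_{2j-1})\,v_\sigma,\qquad
\|g_\sigma\|_G\lesssim r^{1/2},\quad\|v_\sigma\|_G\lesssim r^{-3/2}.
\end{equation}
Both $g_\sigma$ and $v_\sigma$ are supported within distance $\lesssim r$ of $x$, and $v_\sigma$ depends only on $\sigma$ and $r$.
\end{lemma}

\begin{proof}
Let $d_i'\le4\Lambda r^2$ be the distance from $i$ to the nearest mark. It takes each value other than $d_i$ with probability at most $Cr^{-2}$. By \eqref{atom}, \eqref{link} and the convexity of norms,
\begin{equation}\label{coilpi}
\|\pi_i\|_G\lesssim E(1+d_i')^{-1/4}\lesssim(1+d_i)^{-1/4}+r^{-1/2}.
\end{equation}
Call $i$ a \emph{bulk time} if $d_i\ge20\Lambda r^2$. For such $i$ we similarly have $\|\pi_i\|_2\lesssim E(1+d_i')^{-3/4}\lesssim r^{-3/2}$. Unconditioned marks are invariant under even time shifts, and $\pi_i$ is determined by the marks in boundedly many windows. So the laws at two bulk times of equal parity differ by at most $Ce^{-c\Lambda}$ in $\ell^1$.

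Let $\pi^0,\pi^1$ be the laws at two consecutive bulk times, even and odd respectively. If there are no such times, then put $\pi^0=\pi^1=0$ and regard all times as non-bulk. One step of the path uses one edge, so $|\langle\pi^0-\pi^1,f\rangle|\le C\|\pi^0\|_2\,\cE(f)^{1/2}$. By \eqref{dual}, $v_\sigma=\frac12(\pi^0-\pi^1)$ has the required norm.

The identity in \eqref{coil} holds with
\[
g_\sigma=\sum_{a<i\le b}\omega_i\big(\pi_i-\pi^{i\bmod2}\big)+\tfrac12(\Omega_b-\Omega_a)(\pi^0+\pi^1).
\]
The last term and the bulk times contribute $\lesssim1$ to $\|g_\sigma\|_G$. There are at most $C\Lambda r^2\le\rho^{22}$ other times, and by \eqref{coilpi} the sum of $\|\pi_i-\pi^{i\bmod2}\|_G^2$ over them is $\lesssim r$. Now apply \eqref{conc}.
\end{proof}

\subsection{The schedule}\label{ss:sched}

The cable will lie along $[0,\ell]e_1$, where
\begin{equation}
\ell=\rho^{13}\lfloor n\rho^{-25}\rfloor,\qquad\text{so that}\qquad\tfrac12\Phi\le\ell\rho^2\le\Phi .
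\end{equation}
Pearls of type $r$ will sit at the multiples of $s_r=r^2\rho^3$. Note that $s_r$ divides $\ell$.

\begin{proposition}\label{prop:sched}
For typical charges, $(0,n]$ can be partitioned into strands and coils with matching endpoints in $[0,\ell]e_1$, starting at the origin, such that:\\
{\rm (S1)} Each interval of length $\rho^5$ on the axis contains the starting points of $\lesssim\rho^3$ strands.\\
{\rm (S2)} Each coil has $|\Omega_b-\Omega_a|\le3\Lambda$. Coils of type $r$ start at multiples of $s_re_1$, and each multiple is used by $\lesssim\rho^3$ of them.\\
{\rm (S3)} The coils of type $r$ have total length $\lesssim\Phi r^2$.\\
The partition, the types and the endpoints are functions of $(\Omega_{2j})_j$.
\end{proposition}

\begin{proof}
All times in this proof are even. We use only \eqref{holder} and Lemma~\ref{lem:typ}. The proof has 4 Steps.

\step{1. Neutral cores} Call an excursion $(a,b)$ \emph{deep} if its depth is at least $\Lambda^4\rho^3$. Its type is the largest type $r$ such that $r^2\rho$ is at most the depth. Then $r\ge\frac12\Lambda^2\rho$, so the depth exceeds $3\Lambda r\rho^2$. Let $a'$ and $b'$ be the first and the last time in $(a,b)$ at which $D\ge3\Lambda r\rho^2$. We call $(a',b']$ the \emph{core}, and $(a,a']$ and $(b',b]$ the \emph{flanks}.

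On the excursion, $D_t$ is at most both $|\Omega_t-\Omega_a|$ and $|\Omega_t-\Omega_b|$. By \eqref{holder} and Lemma~\ref{lem:typ}(i),
\begin{equation}\label{flank}
r^2\rho^4\le\text{length of a flank}\lesssim r^2\rho^4 .
\end{equation}
Two steps change $\Omega$ by at most $3\Lambda$, so $|\Omega_{b'}-\Omega_{a'}|\le3\Lambda$. If $r<\rho^5$, then the depth is less than $4r^2\rho$, and the core has length $\lesssim r^4\rho^2$ by Lemma~\ref{lem:typ}(i). By Lemma~\ref{lem:typ}(ii),
\begin{equation}\label{few}
\text{an interval of length $r^2\rho$ contains the levels of at most $\Lambda$ excursions of type $r$.}
\end{equation}

The non-empty cores will be the coils. Each component of the remaining time set contains a flank or equals $(0,n]$, so it has length at least $\rho^6$. Cut these components into intervals with lengths in $[\rho^6,2\rho^6]$. These will be the strands.

\step{2. Positions on a line} For a deep excursion of type $r$ and level $\lambda$, choose $\gamma\in[s_r,2s_r)$ such that $\rho^2\lambda+\gamma$ is a multiple of $s_r$. Let $\Gamma(t)$ be equal to $\gamma$ on $[a',b']$, equal to $0$ at $a$ and $b$, and linear on the flanks. Outside deep excursions let $\Gamma(t)=0$. Define
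\[
y(t)=\rho^2M_t+\Gamma(t).
\]
On a core, $y$ is a constant multiple of $s_r$. By \eqref{few}, each multiple is used by at most $\Lambda$ cores of type $r$. By \eqref{flank}, the slope of $\Gamma$ on a flank is at most $2/\rho$ and $\gtrsim1/\rho$ in absolute value. Hence, by \eqref{holder},
\begin{equation}\label{yreg}
|y(t)-y(t')|\le4\Lambda\rho^5\ \text{ if }|t-t'|\le2\rho^6,\qquad \max_t|y(t)|\lesssim n\rho^{-9}.
\end{equation}
For the last bound we used that $mn+\sqrt n\le Cn\rho^{-11}$.

\step{3. Occupation times} Let $K$ be an interval of length $\rho^5$. We claim that $y(t)\in K$ for $\lesssim\rho^6$ times $t$ outside the cores.

The excursions of type $r$ during which $y$ visits $K$ have their levels in an interval of length $Cr^2\rho$. By \eqref{few} there are $\lesssim1$ of them. Each of their flanks spends time $\lesssim\rho^6$ in $K$, and there are $O(\log n)$ types.

Outside deep excursions, $y(t)\in K$ means that $M_t$ lies in a given interval of length $\rho^3$. This happens on at most two time intervals. By Lemma~\ref{lem:typ}(ii) these contain at most $\Lambda$ deep excursions. Removing them leaves $\lesssim1$ time intervals, on each of which $\Omega$ has oscillation $\lesssim\rho^3$. By Lemma~\ref{lem:typ}(i) each has length $\lesssim\rho^6$. This proves the claim.

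Together with \eqref{yreg}, the claim shows that $\lesssim1$ strands start at a time $t$ with $y(t)\in K$.

\step{4. Folding} Let $\varphi(y)$ be the distance from $y$ to $2\ell\Z$. To each endpoint $t$ of the partition assign the site $2\lfloor\varphi(y(t))/2\rfloor e_1$. The map $\varphi$ is $1$-Lipschitz and sends multiples of $s_r$ to multiples of $s_r$, so we do obtain strands and coils. By \eqref{yreg}, $\varphi$ has $\lesssim n\rho^{-9}/\ell\le C\rho^3$ monotone branches over the range of $y$. This gives (S1) and (S2).

For $r<\rho^5$ there are $\lesssim\rho^3\ell/s_r=\ell r^{-2}$ coils of type $r$, each of length $\lesssim r^4\rho^2$, which gives (S3). For $r=\rho^5$, (S3) holds because $\Phi r^2=n$.
\end{proof}

\subsection{Conclusion}\label{ss:concl}

Let $\mu$ be the law obtained by filling in the strands and coils of Proposition~\ref{prop:sched} independently, and let $\bar q=E_\mu[q]$. The proof of Proposition~\ref{prop:lower} has 3 Steps.

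\step{1. Entropy and volume} By (S1) there are $\lesssim\ell\rho^{-2}$ strands, each with at most $2\rho^4$ links. By (S2)--(S3), the coils of type $r$ have $\lesssim\Phi+\ell r^{-2}$ links. So there are always $\lesssim\Phi$ links in total. Given the times and positions of their endpoints, Lemma~\ref{lem:link} bounds the density of the path with respect to $\bP$ by $\exp(\Lambda^C\Phi)$. Averaging over the endpoints, we get
\begin{equation}\label{dens}
\mu\le\exp(\Lambda^C\Phi)\,\bP .
\end{equation}
Moreover, all paths in the support of $\mu$ stay in one set $U$, with
\begin{equation}
|U|\lesssim\ell\rho^2+\sum_r\frac{\ell}{s_r}\,r^3=\ell\rho^2+\sum_r\ell r\rho^{-3}\lesssim\Phi .
\end{equation}

\step{2. The mean field} Group the strands according to the interval $[j\rho^5,(j+1)\rho^5)$ in which they start. By (S1) and Lemma~\ref{lem:strand}, each group has mean charge of norm $\lesssim\rho^3\rho^{1/2}$. By Lemma~\ref{lem:orth},
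\[
\Big\|\sum_{\text{strands}}\bar q_\sigma\Big\|_G^2\lesssim\frac{\ell}{\rho^5}\,\rho^7\le\Phi .
\]
In the same way, (S2) and Lemma~\ref{lem:coil} give, for each type $r$,
\[
\Big\|\sum_{\text{coils of type }r}g_\sigma\Big\|_G^2\lesssim\frac{\ell}{s_r}\,\rho^6r=\frac{\ell\rho^3}{r}\le\Phi .
\]
It remains to add up the alternating terms in \eqref{coil}. Condition on the unordered pairs $\{\omega_{2j-1},\omega_{2j}\}$. This fixes the schedule and the vectors $v_\sigma$, while the differences $\omega_{2j}-\omega_{2j-1}$ keep independent uniform signs. By Lemma~\ref{lem:conc}, \eqref{holder} and (S3), the sum of these terms has squared norm $\lesssim\sum_r\Phi r^2\,r^{-3}\lesssim\Phi$ for typical charges. Altogether,
\begin{equation}\label{mean}
\|\bar q\|_G^2\lesssim\Phi .
\end{equation}

\step{3. The fluctuations} Reveal the path in $O(\log n)$ rounds: first the marks in the odd-numbered windows of all coils, then those in the even-numbered windows, then the bisections of the strands, and finally the bisections of the links, one generation per round. We claim that in each round the conditional mean of $q$ changes by a sum of at most $n$ conditionally independent centred vectors in $\R^U$ of $\ell^2$-norm $\lesssim1$.

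The bisection of $\sigma$ into $\sigma',\sigma''$ contributes $\bar q_{\sigma'}+\bar q_{\sigma''}-\bar q_\sigma$. So for these rounds the claim follows from \eqref{linkq} and Lemma~\ref{lem:strand}. For the first two rounds, recall that every window contains between $1$ and $4\Lambda$ marks. Hence the mean charge of a coil given its marks has the form $\sum_jF_j$, where $F_j$ depends only on windows $j$ and $j+1$ and is a sum of $\lesssim1$ mean charges of links. Thus $\|F_j\|_2\lesssim1$, and each $F_j$ involves only one window of each round. Grouping the increments by window proves the claim.

Apply Lemma~\ref{lem:bal} in each round, conditionally on the previous rounds. This gives
\[
\mu\big(\|q-\bar q\|_G^2\le\Lambda^C\Phi\big)\ge\exp(-\Lambda^C\Phi).
\]
By \eqref{dens} and \eqref{mean}, we get $\bP(H_n^\omega\le\Lambda^C\Phi)\ge\exp(-\Lambda^C\Phi)$ with a larger $C$. Proposition~\ref{prop:lower} follows.\qed

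\section{Regular paths: proof of the main theorems}\label{s:upper}

In Section~\ref{ss:regular} we show that the paths of cost at most $F$ satisfy certain geometric constraints. In Section~\ref{ss:electro} we show that these constraints limit the transport of charge. Sections~\ref{ss:prooffe}--\ref{ss:proofpath} derive the theorems.

\subsection{Coarse-graining}\label{ss:regular}

Put $\eta=\gep/10$, and let $u\in[1,\sqrt n]$ be an integer. For a finite set $A\subset\Z^3$, call a site $x$ \emph{$A$-thick} if $|A\cap B(x,\Lambda u)|>\eta^2u^3$. Let $T(A,u)$ be a maximal set of $A$-thick sites with mutual distances larger than $2\Lambda u$. Then
\begin{equation}\label{Tsize}
|T(A,u)|\le\eta^{-2}|A|u^{-3},
\end{equation}
and every $A$-thick site is within distance $2\Lambda u$ of $T(A,u)$.

Divide $(0,n]$ into blocks $I_j=(ju^2,(j+1)u^2]\cap(0,n]$, and let $\Delta_j=\max_{i\in I_j}|S_i-S_{ju^2}|$. Call block $j$ \emph{loose} if $\Delta_j>\Lambda u$ or if $S_{ju^2}$ is not $\cR$-thick. Any other block lies, together with its starting point, in a single ball $B(y,3\Lambda u)$ with $y\in T(\cR,u)$.

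For a large constant $C_0$, a path is \emph{$F$-regular} if the following hold for all integers $u\in[1,\sqrt n]$:
\begin{itemize}
\item[(R1)] $H_n^\omega\le F$ and $|\cR|\le F$.
\item[(R2)] $\sum_{j\text{ loose}}(1+\Delta_j/u)\le C_0F$.
\item[(R3)] For every $A\subset\cR$, at most $4\eta n+2C_0Fu^2$ monomers lie in $A$ at distance more than $3\Lambda u$ from $T(A,u)$.
\end{itemize}

\begin{lemma}\label{lem:reg}
Let $F\ge\sqrt n$. With $\bbP^\delta$-probability at least $1-e^{-cF}$, the paths that are not $F$-regular contribute at most $e^{-cF}$ to $Z_n^{\omega,\beta}$.
\end{lemma}

\begin{proof}
By Markov's inequality it suffices to bound the $\bbP^\delta$-expectation of this contribution by $e^{-cF}$. The proof has 3 Steps.

\step{1} Paths with $H_n^\omega>F$ contribute at most $e^{-\beta F}$. Since $\omega_1$ is non-degenerate, $\bbE^\delta[e^{-\beta(x+\omega_1)^2/2}]\le e^{-c}$ uniformly in $x\in\R$ and $\delta\in[0,1]$. For a fixed path the variables $q(x)$ are independent. So \eqref{dual} gives $\bbE^\delta[e^{-\beta H_n^\omega}]\le e^{-c(|\cR|-1)}$. This deals with (R1).

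As $H_n^\omega\ge0$, it remains to bound the $\bP$-probability that $|\cR|\le F$ while (R2) or (R3) fails. There are at most $e^{CF}$ pairs $A\subset V$ with $V$ connected, $0\in V$ and $|V|\le F$. We may therefore fix $u$, $V$ and $A$, and work on the event $\{\cR=V\}$, provided that we obtain bounds of the form $Ce^{-C_0F}$.

\step{2} We use $p_t\le Ct^{-3/2}$ and $\bP(\Delta_j>su)\le Ce^{-cs^2}$. Define loose blocks with $V$ in place of $\cR$, and let $Y_j=(1+\Delta_j/u)\mathbf 1_{\{j\text{ loose}\}}$.

A complete block that starts at a site which is not $V$-thick ends in $V$ with probability at most $C\eta^2+Ce^{-c\Lambda^2}=o(1)$. By Cauchy--Schwarz, the conditional expectation of $e^{Y_j}\mathbf 1_{\{S_{(j+1)u^2}\in V\}}$ is then at most $1$. From a $V$-thick site it is at most $1+1/n$. An incomplete last block contributes a bounded factor. Hence $\bE[\exp(\sum_jY_j);\cR=V]\le C$, which gives the bound for (R2).

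\step{3} A monomer counted in (R3) belongs to a block with $\Delta_j>\Lambda u$, or to a block that starts at a site which is not $A$-thick. Under (R2), blocks of the first kind have at most $C_0Fu^2$ monomers.

For a block of the second kind, let $Y_j'\in[0,1]$ be $u^{-2}$ times the number of its monomers in $A$. Put $Y_j'=0$ for the other blocks. The conditional mean of $Y_j'$ is at most
\[
u^{-2}\sum_{t\ge1}\min\{1,C\eta^2u^3t^{-3/2}\}+Ce^{-c\Lambda^2}\le C\eta^{4/3}\le\eta .
\]
There are at most $2n/u^2$ blocks, so $\bE[\exp(\sum_jY_j')]\le\exp(4\eta n/u^2)$. This gives the bound for (R3).
\end{proof}

\subsection{Transport of charge}\label{ss:electro}

\begin{lemma}\label{lem:electro}
Assume \eqref{holder}, and let the path be $F$-regular. Let $u\in[1,\sqrt n]$ be an integer and let $s\ge10\Lambda u$. If $J$ balls of radius $s$ contain at least $\gep n/2$ monomers, then
\begin{equation}\label{master}
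\delta n\lesssim\sqrt{FJs}+\frac Fu+\sqrt{\frac{nFu}{s}}+\frac{Fu^3}{s}+\sqrt n .
\end{equation}
\end{lemma}

\begin{proof}
The proof has 3 Steps.

\step{1. A test function} Let $K$ be the union of the $J$ balls. Call the balls $B(y,3\Lambda u)$, $y\in T(\cR,u)$, \emph{small}. Give an edge length $0$ if it lies in a small ball and length $1$ otherwise, and let $\mathrm{d}$ be the resulting pseudo-metric. Put
\[
f(x)=\big(1-\mathrm{d}(x,K)/s\big)_+ .
\]
Then $f=1$ on $K$, $f$ is constant on each small ball, and $f$ changes by at most $1/s$ along an edge.

Suppose that $f(x)>0$ and that $x$ is at Euclidean distance more than $2s$ from $K$. Then some lattice path from $x$ leaves $B(x,2s)$ using fewer than $s$ edges of length $1$. Stop it when it first leaves. By jumping to its last visit to each small ball it enters, we see that it meets at least $s/(6\Lambda u)$ small balls. Their centres lie in $B(x,3s)$. By double counting and \eqref{Tsize}, the number of such $x$ is at most $C|T(\cR,u)|s^2\Lambda u\lesssim Fs^2u^{-2}$. At most $CJs^3$ sites are within distance $2s$ of $K$. Hence $\cE(f)\lesssim Js+Fu^{-2}$, and by \eqref{dual} and (R1),
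\begin{equation}\label{qf}
\langle q,f\rangle\lesssim\sqrt{FJs}+F/u .
\end{equation}

\step{2. The noise} Let $\xi_i=\omega_i-m$, and let $h_i=f(S_{ju^2})$ for $i\in I_j$. We have $f(S_i)=h_i$ unless block $j$ is loose, in which case $|f(S_i)-h_i|\le C\Delta_j/s$. By (R2) and $|\xi_i|\le\Lambda$,
\[
\sum_i|\xi_i|\,|f(S_i)-h_i|\lesssim Fu^3/s,\qquad \sum_i|h_{i+1}-h_i|\le CFu/s .
\]
For $\lambda\in(0,1)$, the set $\{i\colon h_i>\lambda\}$ consists of some number $k_\lambda$ of intervals, and $\int_0^1k_\lambda\,\mathrm{d}\lambda\le1+CFu/s$. By \eqref{holder} and Cauchy--Schwarz,
\[
\Big|\sum_i\xi_ih_i\Big|\le\int_0^1\Lambda\sqrt{nk_\lambda}\,\mathrm{d}\lambda\lesssim\sqrt n+\sqrt{nFu/s}.
\]

\step{3. The bias} Finally,
\[
\langle q,f\rangle-\sum_i\xi_if(S_i)=m\sum_if(S_i)\ge\tfrac12m\gep n\gtrsim\delta n .
\]
Combine this with \eqref{qf} and Step~2.
\end{proof}

\subsection{Free energy}\label{ss:prooffe}

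We prove Theorem~\ref{thm:fe}. In view of Proposition~\ref{prop:lower}, it remains to show that $-\log Z_n^{\omega,\beta}\gtrsim\Phi$.

Let $L$ be a large power of $\Lambda$. The implicit constants in the next two paragraphs do not depend on $L$. Put
\[
u_0=L\rho^5,\qquad F=\frac{n}{2C_0u_0^2}=\frac{\Phi}{2C_0L^2}.
\]
By Lemma~\ref{lem:reg}, it suffices to show that under \eqref{holder} no path is $F$-regular. Suppose that one is. By (R2) and \eqref{Tsize} at scale $u_0$, at least $n/2$ monomers lie in $J$ balls of radius $3\Lambda u_0$, where
\[
J\lesssim Fu_0^{-3}\le L^{-5}n\rho^{-25}.
\]

In the collapsed phase this gives $J<1$ for large $L$, which is impossible. In the necklace phase, apply Lemma~\ref{lem:electro} with $u=\rho$ and $s=L^2\rho^{13}\ge3\Lambda u_0$. Divide \eqref{master} by $\delta n$, which is at least $cn\rho^{-11}$ and at least $n^{14/25}$. The result is
\[
1\lesssim L^{-5/2}+L^{-2}+L^{-2}+L^{-4}\rho^{-9}+n^{-3/50},
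\]
which is false for large $L$.\qed

\subsection{Path properties}\label{ss:proofpath}

We prove Theorems~\ref{thm:coll}--\ref{thm:diam}. By Proposition~\ref{prop:lower} and Lemma~\ref{lem:reg}, there is an $F\approx\Phi$ such that the path is $F$-regular with overwhelming probability. Fix such a path, and assume \eqref{holder}. Let $L$ be a power of $\Lambda$, large compared to the implicit factors in Lemma~\ref{lem:electro} and in $F\lesssim\Phi$. From now on $L$ is absorbed in the notation $\lesssim$. The proof has 4 Steps.

\step{1. Large balls} In the necklace phase, apply Lemma~\ref{lem:electro} with $u=L\rho$ and $s\ge L^4\rho^{13}$. The last four terms in \eqref{master} are negligible compared to the left-hand side. Hence $Js\gtrsim\delta^2n^2/\Phi\ge cn\rho^{-12}$. Since $N$ is non-increasing in the radius,
\begin{equation}\label{Nlarge}
N(s,\gep/2)\gtrsim\frac{n\rho^{-12}}{\max\{s,\rho^{13}\}}\qquad\forall\,s\ge1 .
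\end{equation}
In the collapsed phase \eqref{Nlarge} is trivial, because its right-hand side is bounded.

\step{2. Small sets} Let $A\subset\cR$ contain at least $\gep n$ monomers. We claim that $|A|\gtrsim\Phi$.

If $\rho^5<L$, then this follows from \eqref{Nlarge} with $s=1$. Otherwise put $u_1=\lceil\rho^5/L\rceil$, so that $2C_0Fu_1^2\le\gep n/10$. By (R3) and \eqref{Tsize}, at least $\gep n/2$ monomers lie in $\lesssim|A|\rho^{-15}$ balls of radius $\lesssim\rho^5$. By \eqref{Nlarge} this number is $\gtrsim n\rho^{-25}$, which proves the claim.

The claim gives $|\cR|\gtrsim\Phi$, and also
\begin{equation}\label{Nsmall}
N(u,\gep)\gtrsim\Phi u^{-3}\qquad\forall\,u\ge1 .
\end{equation}

\step{3. Upper bound on the covering numbers} Suppose that $\rho^5\ge L$. By (R2) and \eqref{Tsize} at scale $u_1$, all but $\gep n$ monomers lie in $\lesssim\Phi\rho^{-15}$ balls of radius $\lesssim\rho^5$. If $\rho^5<L$, then the same follows from $|\cR|\le F$. Covering these balls by smaller ones, we get
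\begin{equation}\label{Nup}
N(u,1-\gep)\lesssim\frac{\Phi}{\min\{u,\rho^5\}^3}\qquad\forall\,u\ge1 .
\end{equation}
Since $N$ is non-decreasing in $\theta$ and $\Phi\rho^{-15}=n\rho^{-25}$, the bounds \eqref{Nlarge}--\eqref{Nup} prove Theorems~\ref{thm:coll} and~\ref{thm:neck}.

\step{4. Diameter} Clearly $\diam\cR\le|\cR|\le F$. There is a function $f$ with $f=1$ on $\cR$ and $\cE(f)\le C\diam\cR$, namely a linear cutoff around a ball containing $\cR$. By \eqref{dual}, $\Omega_n^2=\langle q,f\rangle^2\le CF\diam\cR$. Together with Step~2, this proves Theorem~\ref{thm:diam}.\qed

\appendix

\section{Properties of the charges}\label{AppA}

Uniformly in $\delta\in[0,1]$, the variance of $\omega_1$ under $\bbP^\delta$ is bounded away from $0$ and $\infty$, and $\|\omega_1-m\|_{L^p}\le Cp$ for $p\ge1$.

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Symmetrisation, the Khintchine--Kahane inequality and Minkowski's inequality give, for $p\ge2$,
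\[
\Big\|\sum_i\xi_iv_i\Big\|_{L^p}\le C\sqrt p\,\Big\|\sum_i\xi_i^2\|v_i\|^2\Big\|_{L^{p/2}}^{1/2}\le Cp^{3/2}\Big(\sum_i\|v_i\|^2\Big)^{1/2}.
\]
Take $p=(\log n)^{5/4}$, so that $p^{3/2}=o(\Lambda)$, and apply Markov's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:typ}]
(i) By the Berry--Esseen theorem, $\bbP^\delta(|\Omega_t|\le h)\le Ch/\sqrt t$ for $h\ge1$. So there is an even constant $K$ such that an increment over time $Kh^2$ exceeds $h$ in absolute value with probability at least $1/2$. An interval of length $\Lambda h^2$ contains $c\Lambda$ independent such increments. The failure probability is thus at most $e^{-c\Lambda}$, and we take a union bound over the intervals and over $h$.

(ii) Consider the walk $\Omega$ at even times, or its negative. Since $mh\le C$ and $h\ge\rho^3\to\infty$, the invariance principle gives a uniform $c>0$ with the following property: with probability at least $c$, the walk gains $2h$ before it falls $h$ below its running maximum. After a failure, restart when the walk is next at its running maximum. By the strong Markov property, the number of excursions of depth at least $h$ that occur before the walk has gained $2h$ is dominated by a geometric random variable. It exceeds $\Lambda/2$ with probability at most $e^{-c\Lambda}$.

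Take a union bound over $h$ and over the starting time. This handles the excursions before $\Omega$ first reaches its overall maximum, where $M$ is the running maximum. For the later ones apply the same argument to $t\mapsto\Omega_{n-t}-\Omega_n$.
\end{proof}

\section{Estimates for links}\label{AppB}

\begin{proof}[Proof of Lemma~\ref{lem:link}]
Put $z=y-x$. The lengths of the successive halves decay geometrically, and a link of length $t'$ has displacement at most $\Lambda^2\sqrt{t'}$. This gives the confinement.

Under the bridge law the steps are exchangeable. A half has length $t'\in[t/3,2t/3]$, and its mean displacement has norm $|z|t'/t\le\sqrt{2/3}\,\Lambda^2\sqrt{t'}$. Condition on the multiset of steps and apply Hoeffding's inequality for sampling without replacement~\cite{H63} to each coordinate. This shows that a half fails to be a link with probability at most $Ce^{-c\Lambda^4}$. There are fewer than $t$ bisections, which gives the bound on the density.

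If $t\le\Lambda^6$, then \eqref{link} is trivial, because $p_t(z)\ge6^{-t}$. Otherwise $|z|/t\le1/\Lambda$. Tilt the step distribution exponentially, with a parameter $\theta\in\R^3$ chosen such that the mean step is $z/t$. Then $|\theta|\le C|z|/t$. The local limit theorem holds uniformly for small $\theta$, so the tilted transition probabilities satisfy $p_j^\theta\le C(1+j)^{-3/2}$ and $p_t^\theta(z)\ge ct^{-3/2}$. Hence
\[
p_t(z)\ge e^{-\theta\cdot z}p_t^\theta(z)\ge ct^{-3/2}e^{-C\Lambda^4}.
\]
Tilting does not change the bridge, so its marginal at time $i$ is
\[
\frac{p^\theta_{i-a}(\cdot-x)\,p^\theta_{b-i}(y-\cdot)}{p_t^\theta(z)}\le C(1+d_i)^{-3/2}.
\]
The bound on the density transfers this to $\pi_i$.
\end{proof}

\end{document}
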